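\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Con}[Th]{Construction}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\git}{/\!\!/}

\begin{document}
\title{On the Berkovich spaces of reductive quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quotient map $X\to X\git G$ for a split connected reductive group induces a homotopy equivalence of Berkovich spaces. The scheme $X$ may be singular, and the ground field is any complete non-archimedean field. This implies a non-archimedean form of the Conner conjecture. As applications, we show in every characteristic that a reductive quotient of a smooth variety has no higher cdh-cohomology with integer coefficients, that its lowest negative $K$-group vanishes, and that the dual complex of a resolution of an isolated reductive quotient singularity is contractible.
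\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Sec1}

Passing to a quotient can create bad singularities, but it tends to create little topology. We recall two classical instances.

Conner conjectured, and Oliver proved in \cite{Oliver}, that the orbit space of a compact Lie group acting on a Euclidean space is contractible. Neeman \cite{Neeman} and Kraft, Petrie and Randall \cite{KPR} studied the same question for complex reductive groups. In particular, a reductive quotient of a contractible affine complex variety is contractible.

The second instance comes from resolution of singularities. Let $Y$ have an isolated singularity, and let $E$ be the simple normal crossings exceptional divisor of a resolution. Over a perfect field, the homotopy type of the dual complex $\Delta(E)$ depends only on $Y$, by a theorem of Thuillier \cite{THU}. For quotients of smooth varieties by finite groups this complex is contractible. We refer to the McKay principle of Kerz and Saito \cite{KS}, and to de Fernex, Koll\'ar and Xu \cite{dFKX}.

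Berkovich spaces provide a common setting for these statements. Let $k$ be a complete non-archimedean field, possibly trivially valued. All schemes below are separated and of finite type over the ground field, and $X^{an}$ denotes the topological space underlying the analytification of $X$. For trivially valued $k$ we also use the compact subspace $X^\beth\subset X^{an}$ of points that have a center on $X$. Molokov and Vologodsky \cite{MV} identified $H^*(X^{an},\Z)$ with $H^*_{cdh}(X,\Z)$ over a trivially valued field admitting resolution of singularities. They used the equivariance of Thuillier's homotopy to show that the higher groups vanish for quotients of smooth varieties by finite groups.

We ask what happens for reductive groups. For a smooth complex variety $X$, the answer is given by the minimal model program. Braun, Greb, Langlois and Moraga \cite{BGLM} showed that $X\git G$ is of klt type. For such varieties, contractibility of dual complexes is proved in \cite{dFKX} and by Burke \cite{Burke}, and vanishing of the lowest negative $K$-group by Burke, Popa and Shen \cite{BPS}. This route is not available in characteristic $p$, where every reductive group that is not linearly reductive has a representation whose ring of invariants is not Cohen--Macaulay \cite{Kemper}. It also gives no information when $X$ has arbitrary singularities. We have not seen the remaining cases stated as a formal conjecture, and we know of no earlier treatment of them. We settle them here.

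Recall that an invariant morphism $\pi\colon X\to Y$ is a \emph{good quotient} if it is affine and $\mathcal O_Y=(\pi_*\mathcal O_X)^G$. Our main result is the following.

\begin{Th}\label{Int1}
Let $G$ be a split connected reductive group over $k$, and let $\pi\colon X\to Y$ be a good quotient by $G$ with $Y$ quasi-projective. Then $\pi^{an}\colon X^{an}\to Y^{an}$ is a homotopy equivalence. If $k$ is trivially valued, so is $\pi^\beth\colon X^\beth\to Y^\beth$.
\end{Th}

In section~\ref{Sec6} we prove a stronger statement (Theorem~\ref{Main}), which applies over every open subset of $Y^{an}$ or $Y^\beth$. In the next three results the reductive group may be disconnected and non-split. The first is an analogue of the Conner conjecture.

\begin{Cor}\label{Int2}
Let $\pi\colon X\to Y$ be a good quotient by a reductive group, with $Y$ quasi-projective. If $X_L^{an}$ is contractible for every finite extension $L/k$, then $Y^{an}$ is contractible.
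\end{Cor}

For example, if $V$ is a representation of $G$, then every non-empty Zariski open subset of $V\git G$ has contractible analytification. Taking the trivial valuation, we obtain purely algebraic statements. They do not assume resolution of singularities.

\begin{Th}\label{Int3}
Let $\pi\colon X\to Y$ be a good quotient by a reductive group $G$ over a perfect field.
\begin{enumerate}
\item If $G$ is split and connected, then $\pi^*\colon H^*_{cdh}(Y,\Z)\to H^*_{cdh}(X,\Z)$ is an isomorphism.
\item If $X$ is smooth, then $H^i_{cdh}(Y,\Z)=0$ for $i>0$. If moreover $d=\dim Y>0$, then $K_{-d}(Y)=0$.
\end{enumerate}
\end{Th}

Our last result extends the McKay principle to reductive groups.

\begin{Th}\label{Int4}
Let $k$ be perfect and trivially valued. Let $Y$ be a quasi-projective good quotient of a smooth $k$-scheme by a reductive group, and let $Z\subset Y$ be closed and nowhere dense. Suppose that $f\colon\widetilde Y\to Y$ is proper and an isomorphism over $Y-Z$, that $\widetilde Y$ is smooth, and that $E=f^{-1}(Z)_{red}$ is a simple normal crossings divisor. Then $\Delta(E)$ is homotopy equivalent to $Z^\beth$. In particular, $\Delta(E)$ is contractible if $Z$ is a point.
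\end{Th}

The difficulty in Theorem~\ref{Int1} is that $\pi$ is not proper, so it is not enough to study its fibers. We first treat proper actions of $\GL_n$, for which we exhaust $X^{an}$ by compact sets with contractible fibers over the quotient. We then multiply $X$ by a rational projective variety and choose a generic linearization, as in the theory of variation of quotients \cite{Thaddeus}. This replaces $\pi$ by a projective morphism whose fibers have the same homotopy types. Finally, we contract the fibers of $\pi$ using the instability theory of Kempf \cite{Kempf}.

The plan of the paper is the following. Section~\ref{Sec2} collects the topological tools. In section~\ref{Sec3}, we recall the facts on analytification that we need and treat finite quotients and torsors. Section~\ref{Sec4} deals with proper actions, and section~\ref{Sec5} with affine schemes having one closed orbit. The results stated above are proved in section~\ref{Sec6}.

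\section{Equivalences and descent}\label{Sec2}

In this section, all spaces are locally compact and Hausdorff. To treat fundamental groups and cohomology together, we use sheaves of spaces. Let $K$ be a truncated homotopy type, that is, one whose homotopy groups vanish above some degree. We denote by $K_T$ the constant sheaf on $T$ with value $K$, and by $\Gamma(T,K)$ its space of sections.

The functor $\Gamma(-,K)$ satisfies descent for open covers and is homotopy invariant \cite[Section A.2]{HA}. For paracompact $T$, the set $\pi_0\Gamma(T,K)$ is the set of homotopy classes of maps $T\to K$ \cite[Theorem 7.1.0.1]{HTT}. For a proper map $f\colon S\to T$, the stalk of $f_*K_S$ at $t$ is $\Gamma(f^{-1}(t),K)$ \cite[Corollary 7.3.1.18]{HTT}. Equivalences of truncated sheaves are detected on stalks.

\begin{Def}
A map $f\colon S\to T$ is an \emph{equivalence} if $\Gamma(T,K)\to\Gamma(S,K)$ is a homotopy equivalence for every truncated $K$. It is a \emph{local equivalence} if $f^{-1}(U)\to U$ is an equivalence for every open $U\subset T$. A space is \emph{trivial} if its map to a point is an equivalence.
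\end{Def}

An equivalence between paracompact spaces of CW homotopy type induces equivalences of all Postnikov truncations, so it is a homotopy equivalence. A map $f$ is a local equivalence exactly when $K_T\simeq f_*K_S$ for all $K$. Hence this property is local on $T$. Also, if $f$ is a local equivalence, then $g$ is one if and only if $g\circ f$ is.

\begin{Lemma}\label{top}
Let $f\colon S\to T$ be a continuous map.
\begin{enumerate}
\item If $f$ is proper with trivial fibers, then it is a local equivalence.
\item Let $S_1\subset S_2\subset\ldots$ be compact subsets such that every compact subset of $S$ lies in one of them. If each $S_r\to T$ has trivial fibers, then $f$ is a local equivalence.
\item Suppose that $f$ is proper and is bijective over the complement of a closed subset $T'\subset T$. Put $S'=f^{-1}(T')$. Then
\[
\Gamma(T,K)\simeq\Gamma(T',K)\times_{\Gamma(S',K)}\Gamma(S,K).
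\]
In particular, if $S'\to S$ is an equivalence, then so is $T'\to T$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Assertion (1) is proper base change. In (2), the sets $S_r$ and their interiors are cofinal in each other. Therefore $\Gamma(f^{-1}(U),K)\simeq\lim_r\Gamma(S_r\cap f^{-1}(U),K)$, and we apply (1). For (3), we check the corresponding statement for sheaves on $T$ on stalks. At $t\notin T'$ the fiber product is $*\times_*K$. At $t\in T'$ it is $K\times_{F}F$, where $F=\Gamma(f^{-1}(t),K)$.
\end{proof}

Note that (3) includes descent for finite closed covers.

\section{Berkovich analytification}\label{Sec3}

\subsection{Reminder}
Our references are \cite[Chapter 3]{BerI} and \cite[Section 1]{THU}. The letter $\Omega$ denotes an algebraically closed complete extension of $k$, with valuation ring $\Omega^\circ$. A point $x\in X(\Omega)$ defines a point $[x]\in X^{an}$, and all points arise in this way. Two representatives of a point become equal over a common extension. For trivially valued $k$, we have $[x]\in X^\beth$ if and only if $x\in X(\Omega^\circ)$.

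The space $X^{an}$ is locally compact, Hausdorff, $\sigma$-compact and of finite covering dimension. The maps $X_\Omega^{an}\to X^{an}$ and $(X\times X')^{an}\to X^{an}\times X'^{an}$ are proper and surjective. The fiber of $X^{an}\to Y^{an}$ over $y$ is the analytification of the $\mathcal H(y)$-scheme $X_y$. A proper morphism $X\to Y$ induces a proper map, and in this case $X^\beth$ is the preimage of $Y^\beth$. In particular, a finite morphism that is bijective on geometric points induces a homeomorphism. Analytification commutes with quotients of quasi-projective schemes by finite groups.

We use the theorem of Hrushovski and Loeser \cite[Chapter 14]{HL}: if $X$ is quasi-projective, then $X^{an}$ and its semi-algebraic subsets are locally contractible and have the homotopy type of finite simplicial complexes.

A statement about $X^\natural$ means the statement for $X^{an}$ and, if $k$ is trivially valued, also for $X^\beth$. A finite Zariski cover of $X$ gives an open cover of $X^{an}$ and a closed cover of $X^\beth$. Thus $\Gamma(X^\natural,K)$ satisfies Zariski descent.

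\subsection{Rational fibers}
The following homotopy is due to Berkovich \cite[Section 6.1]{BerI}.

\begin{Con}\label{inflate}
Let $w=(w_1,\ldots,w_m)$ be the coordinates on $\A^m$, and let $\partial_\alpha$ be the Hasse derivatives in $w$. For $x\in(Z\times\A^m)^{an}$ and $t\geq0$, define a point $x_t$ over the same point $z\in Z^{an}$ by
\[
|f(x_t)|=\max_\alpha|\partial_\alpha f(x)|\,t^{|\alpha|}.
\]
It depends continuously on $(x,t)$, we have $x_0=x$, and $|f(x_t)|$ is non-decreasing in $t$. For $t>0$, the point $x_t$ lies over the generic point of a fiber of $Z\times\A^m\to Z$. For $t\geq\max_i|w_i(x)|$, it is the Gauss point $\sigma_t(z)$ of radius $t$ over $z$.
\end{Con}

\begin{Lemma}\label{rational}
Let $P$ be a geometrically irreducible variety covered by open subschemes of $\A^m$. Let $U\subset Z\times P$ be an open subscheme that surjects onto $Z$. Then $U^\natural\to Z^\natural$ is a local equivalence.
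\end{Lemma}
\begin{proof}
If $P'\subset P$ is open and non-empty, then $U\cap(Z\times P')$ still surjects onto $Z$. By Zariski descent, we may therefore assume that $P=\A^m$. For $x\in U^{an}$, all the points $x_t$ lie in $U^{an}$, and so do the points $\sigma_t(z)$ with $t>0$. Put $\rho=\max(1,|w_1(x)|,\ldots,|w_m(x)|)$. Follow $x_t$ from $t=0$ to $t=\rho$, and then $\sigma_t(z)$ from $t=\rho$ to $t=1$. This is a homotopy over $Z^{an}$ from the identity to the projection followed by the section $\sigma_1$.

If $x\in U^\beth$, then $\rho=1$. For $t<1$ the point $x_t$ has the same center as $x$, and the center of $\sigma_1(z)$ is the generic point of a fiber. So the section and the homotopy restrict to $U^\beth\to Z^\beth$.
\end{proof}

In particular, $\A^1$-homotopy equivalences of schemes induce equivalences.

\subsection{Finite quotients and torsors}

\begin{Lemma}\label{finite}
Let $X$ be quasi-projective.
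\begin{enumerate}
\item If $X^{an}$ is trivial and a finite group $\Gamma$ acts on $X$, then $(X/\Gamma)^{an}$ is trivial.
\item If $X_L^{an}$ is trivial for a finite normal extension $L/k$, then $X^{an}$ is trivial.
\end{enumerate}
\end{Lemma}
\begin{proof}
In (1), the space $X^{an}$ is contractible by \cite{HL}. We use two results of Smith theory on finite group actions on $\Z$-acyclic paracompact spaces of finite dimension \cite[Chapter III, \S7]{Bredon}: the orbit space is $\Z$-acyclic, and every subgroup of prime power order has a fixed point.

A covering of $X^{an}/\Gamma$ pulls back to $X^{an}\times F$ for some $\Gamma$-set $F$. A subgroup with a fixed point on $X^{an}$ acts trivially on $F$. The Sylow subgroups generate $\Gamma$, so the covering is trivial. Thus $(X/\Gamma)^{an}$ is simply connected and acyclic. It has CW homotopy type, so it is contractible.

For (2), apply (1) to the $k$-scheme $X_L$ and $\Gamma=\mathrm{Aut}(L/k)$. The morphism $X_L/\Gamma\to X$ is finite and bijective on geometric points.
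\end{proof}

\begin{Lemma}\label{torsor}
Let $G$ be split, connected and reductive, and let $X\to Z$ be a $G$-torsor. Then $X^\natural\to Z^\natural$ is a local equivalence.
\end{Lemma}
\begin{proof}
Let $B$ be a split Borel subgroup. The $B$-torsor $X\to X/B$ is Zariski locally trivial, and $B$ is open in an affine space, so Lemma~\ref{rational} applies to it. The morphism $X/B\to Z$ is proper. Each of its fibers becomes $G/B$ over a finite normal extension, and $G/B$ is covered by translates of the big cell. So the fibers are trivial by Lemmas~\ref{rational} and~\ref{finite}, and we conclude by Lemma~\ref{top}(1).
\end{proof}

\section{Proper actions}\label{Sec4}

In this section $G=\GL_n$. The norm $\|g\|$ of a matrix is the largest absolute value of an entry. The stabilizers in the next statement are finite, but they may be non-reduced or of order divisible by the characteristic.

\begin{Prop}\label{proper}
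Let $G$ act properly on $X$, and let $q\colon X\to M$ be an invariant morphism whose geometric fibers are single orbits. Assume that there is a proper surjection $M'\to M$ which lifts to $X$ Zariski locally on $M'$. Then $q^\natural$ is a local equivalence.
\end{Prop}

Fix a compact subset $N\subset M^{an}$. Its preimage in $M'^{an}$ is a finite union of compact sets on which lifts exist. So there is a compact subset $C\subset X^{an}$ with $q(C)=N$. We use $C$ to attach a lattice to each point over $N$.

\begin{Con}
For $x\in X(\Omega)$ with $q[x]\in N$, put
\[
C(x)=\{g\in G_\Omega^{an}: [g^{-1}x]\in C\}.
\]
This set is non-empty because the fibers of $q$ are orbits, and compact because the action is proper. Enlarging $\Omega$ replaces it by its preimage.

Consider the matrices $h$ whose $i$-th column is some column of an element $g_i\in C(x)$, for $i=1,\ldots,n$. By compactness, $|\det h|$ attains a maximum as $(g_1,\ldots,g_n)$ ranges over all extensions of $\Omega$. This maximum is positive. After enlarging $\Omega$ it is attained at some $h\in G(\Omega)$, which we call \emph{adapted} to $x$. Cramer's rule gives
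\begin{equation}\label{cramer}
\|h^{-1}g\|\leq1\quad\text{for all } g\in C(x).
\end{equation}
Hence two adapted matrices differ on the right by an element of $G(\Omega^\circ)$. Put $\delta(x)=\min_{g\in C(x)}|\det g|$. For an integer $r\geq1$, the set
\[
X_r=\{[x]\in q^{-1}(N): \|h^{-1}\|\leq r,\ \delta(x)\leq r\}
\]
is then well defined.
\end{Con}

For $u\in G(\Omega)$ we have $C(u^{-1}x)=u^{-1}C(x)$. So $u^{-1}h$ is adapted to $u^{-1}x$, and $\delta(u^{-1}x)=\delta(x)/|\det u|$.

\begin{Lemma}\label{compact}
The sets $X_r$ are compact and contain $C$. Every compact subset of $q^{-1}(N)$ lies in one of them.
\end{Lemma}
\begin{proof}
We claim that $[x]\in X_r$ if and only if, over some extension, there are $g_0,\ldots,g_n\in C(x)$ and matrices $a_1,\ldots,a_n$ with
\[
|\det g_0|\leq r,\qquad \|a_i\|\leq r,\qquad \sum_{i=1}^n g_ia_i=1.
\]
Given these, $h^{-1}=\sum h^{-1}g_ia_i$ has norm at most $r$ by \eqref{cramer}. Conversely, write $h=\sum g_ie_i$ with matrix units $e_i$, take $a_i=e_ih^{-1}$, and let $g_0$ attain $\delta(x)$.

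Put $c=g_0^{-1}x$, $b_i=g_0^{-1}g_i$ and $u=\sum b_ia_i=g_0^{-1}$. We see that $X_r$ is the image under $(c,b,a)\mapsto u^{-1}c$ of the subset of $(X\times G^n\times\mathrm{Mat}_n^{\,n})^{an}$ defined by
\[
[c]\in C,\qquad [b_i^{-1}c]\in C,\qquad \|a_i\|\leq r,\qquad \Big|\det\sum b_ia_i\Big|\geq r^{-1}.
\]
This subset is compact because the action is proper.

If $[x]\in C$, then $1\in C(x)$, so $[x]\in X_1$. Finally, let $[x]$ range over a compact subset of $q^{-1}(N)$. By properness, $\|g\|$ and $\|g^{-1}\|$ are uniformly bounded for $g\in C(x)$. This bounds $\delta(x)$, and it bounds $\|h^{-1}\|\leq\|h^{-1}g\|\,\|g^{-1}\|$.
\end{proof}

\begin{Lemma}\label{fibers}
The fibers of $X_r\to N$ are contractible.
\end{Lemma}
\begin{proof}
For $[x]\in q^{-1}(N)$ and $t\in[0,r]$, set
\[
\Phi_t[x]=[(1+hs)^{-1}x],
\]
where $h$ is adapted to $x$ and $s$ is the Gauss point of radius $t$ in the space of matrices over $\Omega$. The matrix $1+hs$ is invertible, since $s$ is zero for $t=0$ and Zariski generic for $t>0$. The Gauss point is invariant under $G(\Omega^\circ)$ and compatible with extension of $\Omega$. So $\Phi_t[x]$ depends only on $[x]$ and $t$.

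Fix $z\in N$ and a point $x_0\in X(\Omega)$ over $z$. Translating $x_0$, we may assume that the identity matrix is adapted to it. The map $\theta\colon G_\Omega^{an}\to q^{-1}(z)$, $u\mapsto[u^{-1}x_0]$, is surjective, and $u^{-1}$ is adapted to $u^{-1}x_0$. Therefore
\[
D:=\theta^{-1}(X_r)=\{u:\|u\|\leq r,\ |\det u|\geq\delta(x_0)/r\}.
\]
This set is compact, and it is non-empty because $C\subset X_r$. Construction~\ref{inflate}, applied to the space of matrices with $0\leq t\leq r$, contracts $D$ within itself to the Gauss point of radius $r$. The identity $(1+u^{-1}s)^{-1}u^{-1}=(u+s)^{-1}$ shows that $\Phi_t(\theta(u))=\theta(u_t)$. The surjection $D\times[0,r]\to\theta(D)\times[0,r]$ is a quotient map, as both spaces are compact Hausdorff. Hence $\Phi$ is a continuous contraction of the fiber $\theta(D)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proper}]
By Lemmas~\ref{compact}, \ref{fibers} and~\ref{top}(2), the map $q^{-1}(N)\to N$ is a local equivalence for every compact $N$. Since $M^{an}$ is locally compact, so is $q^{an}$.

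Now let $k$ be trivially valued. The assumption on $M'$ shows that $X^\beth$ surjects onto $M^\beth$, so we may take $N=M^\beth$ and $C=X^\beth$. For $x_0\in X(\Omega^\circ)$, the valuative criterion for the proper morphism $G\times X\to X\times X$ gives $C(x_0)=\{g:\|g\|\leq1,\ |\det g|=1\}$. Thus the identity matrix is adapted to $x_0$, $\delta(x_0)=1$, and for $r=1$ the set $D$ above equals $C(x_0)$. It follows that $X_1=X^\beth$. We conclude by Lemmas~\ref{fibers} and~\ref{top}(1).
\end{proof}

\section{Affine schemes with one closed orbit}\label{Sec5}

In this section, we contract the fibers of a good quotient by $G=\GL_n$. We remove one at a time the strata of the stratification of Hesselink \cite{Hesselink} and Kirwan \cite{Kirwan}.

\begin{Prop}\label{nullcone}
Let $Z$ be an affine $G$-scheme such that $Z_{\bar k}$ has exactly one closed orbit. Then $Z^{an}$ is trivial.
\end{Prop}
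\begin{proof}
The argument uses finitely many objects defined over $\bar k$. By Lemma~\ref{finite}(2), we may assume that they are all defined over $k$. We give closed subsets their reduced structure.

We begin with the closed orbit $O$. Let $S$ be the reduced stabilizer of a point of $O$. Since $O$ is affine, $S^\circ$ is reductive \cite{Richardson}. We may assume that $S^\circ$ is split and that $S/S^\circ$ is constant. The space $G^{an}$ is trivial by Lemma~\ref{rational}. Hence $(G/S^\circ)^{an}$ is trivial by Lemma~\ref{torsor}, and $(G/S)^{an}$ is trivial by Lemma~\ref{finite}. The morphism $G/S\to O$ is finite and bijective on geometric points, so $O^{an}$ is trivial.

Suppose that $Z\neq O$. By Noetherian induction, it suffices to find a closed invariant subset $Z'$ with $O\subset Z'\subsetneq Z$ such that $Z'^{an}\to Z^{an}$ is an equivalence.

Choose an equivariant closed embedding of $Z$ in a representation $V_1$, and an equivariant morphism $\phi$ from $Z$ to a representation $V_2$ with $\phi^{-1}(0)=O$. Let $\lambda$ be a rational cocharacter of $G$. We denote by $\|\lambda\|$ the Euclidean length of its vector of weights on $k^n$, by $P(\lambda)$ its parabolic subgroup, and by $V^{\geq j}$ the sum of its weight spaces of weight at least $j$ in $V$. The subset
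\[
Z_\lambda=\{z\in Z: z\in V_1^{\geq0},\ \phi(z)\in V_2^{\geq1}\}
\]
is closed and $P(\lambda)$-stable. So $G\times^{P(\lambda)}Z_\lambda\to Z$ is proper, with closed image $GZ_\lambda$.

The closure of every orbit contains $O$. Kempf's theorem \cite[Theorem 3.4]{Kempf} therefore says the following for every $z\in(Z-O)(\bar k)$. Among the $\lambda$ with $z\in Z_\lambda$ there are some of minimal length, called optimal for $z$. They are conjugate to each other, and they all have the same parabolic subgroup.

Only finitely many conjugacy classes of optimal cocharacters occur. Indeed, an optimal $\lambda$ in the diagonal torus is the shortest vector of a convex polyhedron determined by the weights occurring in $z$ and $\phi(z)$. Among these classes choose one of maximal length, represented by $\lambda$. Let $Z'$ be the union of $O$ and the sets $GZ_\mu$, where $\mu$ runs over the other classes. A point with optimal class $\lambda$ lies in none of these $GZ_\mu$, because $\|\mu\|\leq\|\lambda\|$. Thus $Z-Z'$ is exactly the non-empty set of points with optimal class $\lambda$.

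Put $P=P(\lambda)$ and consider $p\colon G\times^PZ_\lambda\to Z$. If $z\notin Z'$ and $g^{-1}z\in Z_\lambda$, then $g\lambda g^{-1}$ is optimal for $z$. So $gPg^{-1}$, and hence $gP$, is determined by $z$. This shows that $p$ is bijective on geometric points over $Z-Z'$. By Lemma~\ref{top}(3), it remains to prove that the inclusion
\[
p^{-1}(Z')=G\times^P(Z_\lambda\cap Z')\subset G\times^PZ_\lambda
\]
induces an equivalence.

The action of an integral multiple of $\lambda$ extends to an action of the monoid $\A^1$ on $Z_\lambda$ and on $Z_\lambda\cap Z'$. A $\lambda$-fixed point of $Z_\lambda$ satisfies $\phi=0$. So $0\in\A^1$ retracts both schemes onto the same subset $O^\lambda$, and their inclusion is an $\A^1$-homotopy equivalence. The two bundles are Zariski locally trivial over $G/P$, and the claim follows by Zariski descent.
\end{proof}

\section{Main results}\label{Sec6}

\subsection{The quotient map}

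\begin{Lemma}\label{stable}
Let $G=\GL_n$ act on an affine scheme $X$ with quotient $Y=X\git G$. There are a projective $G$-variety $P$ as in Lemma~\ref{rational}, an invariant open subscheme $X'\subset X\times P$ that surjects onto $X$, and a projective $Y$-scheme $M$ with a $Y$-morphism $q\colon X'\to M$ satisfying the assumptions of Proposition~\ref{proper}.
\end{Lemma}
\begin{proof}
Let $W$ be the standard representation. Let $P$ be the product of the space of lines in $W^{n}\oplus k$ and the variety of complete flags in $W$. We denote by $Q_i$ the tautological quotient of $W$ of rank $i$, for $1\leq i\leq n$. For positive integers $m_0,\ldots,m_n$, consider the ample linearized line bundle
\[
\mathcal L=\mathcal O(m_0)\otimes\bigotimes_{i=1}^n\big(\mathcal O(i)\otimes\det Q_i\big)^{m_i}
\]
on $X\times P$. Let $X'$ be its semistable locus and $q\colon X'\to M$ the good quotient. Then $M$ is projective over $Y$.

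Write $(w_1,\ldots,w_n,z)$ for the tautological section of $(W^n\oplus k)\otimes\mathcal O(1)$. Then $z$ is an invariant section of $\mathcal O(1)$, and $w_1\wedge\ldots\wedge w_i$ gives an invariant section of $\mathcal O(i)\otimes\det Q_i$. These sections are non-zero, so $X'$ contains the product of $X$ with a dense open subset of $P$.

We now choose the $m_i$ so that no geometric point of $X'$ is fixed by a non-trivial torus. After conjugation, it suffices to consider the non-trivial tori $S$ that arise as reduced identity components of stabilizers in the diagonal torus. There are finitely many of them. At a point fixed by $S$, let $\chi$ and $\eta_i$ be the characters of $S$ on the fibers of $\mathcal O(1)$ and $\det Q_i$. There are finitely many possibilities for these characters. With $\eta_0=0$, the differences $\eta_i-\eta_{i-1}$ are the weights of $S$ on $W$, so some $\eta_i$ is non-zero. Hence the character
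\[
m_0\chi+\sum_{i=1}^n m_i(i\chi+\eta_i)
\]
of $S$ on the fiber of $\mathcal L$ is a non-zero linear function of $(m_0,\ldots,m_n)$. We choose the $m_i$ so that none of these functions vanishes. Then every invariant section of a positive power of $\mathcal L$ vanishes at the points fixed by $S$, as required.

An orbit that is closed in $X'$ is affine. Its reduced stabilizer is therefore reductive \cite{Richardson}, and hence finite by our choice. Every orbit has a closed orbit in its closure, so all orbits in $X'$ are closed and have finite stabilizers. Thus all points of $X'$ are properly stable. The geometric fibers of $q$ are then orbits, and the action is proper \cite[Corollary 2.5]{MFK}.

The stack $[X'/G]$ has finite diagonal, so there is a finite surjection $M'\to[X'/G]$ from a scheme \cite[Theorem 2.7]{EHKV}. The morphism $[X'/G]\to M$ is separated, and it is universally closed by \cite[Theorem 5.3.1]{Alper}. So $M'\to M$ is a proper surjection. It lifts to $X'$ Zariski locally, because $\GL_n$-torsors are Zariski locally trivial.
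\end{proof}

\begin{Th}\label{Main}
Let $\pi\colon X\to Y$ be a good quotient by a split connected reductive group $G$. Then $\pi^\natural$ is a local equivalence.
\end{Th}
\begin{proof}
By Zariski descent, we may assume that $X$ and $Y$ are affine. Choose an embedding $G\subset\GL_n$. The scheme $\widehat X=\GL_n\times^GX$ is affine, and $\widehat X\git\GL_n=Y$. The projections of $\GL_n\times X$ to $X$ and to $\widehat X$ induce local equivalences, by Lemmas~\ref{rational} and~\ref{torsor}. So we may assume that $G=\GL_n$.

Lemma~\ref{stable} gives a commutative square
\[
\begin{array}{ccc}
X'&\longrightarrow&M\\
\big\downarrow&&\big\downarrow\\
X&\longrightarrow&Y.
\end{array}
\]
The left arrow induces a local equivalence by Lemma~\ref{rational}, and the top arrow does so by Proposition~\ref{proper}. The assumptions of both statements are preserved by base change to $\mathcal H(y)$, for any $y\in Y^{an}$. We thus get equivalences
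\[
X_y^{an}\longleftarrow (X'_y)^{an}\longrightarrow M_y^{an}.
\]
A geometric fiber of a good quotient has exactly one closed orbit. By Proposition~\ref{nullcone}, applied over $\mathcal H(y)$, the space $X_y^{an}$ is trivial. Hence so is $M_y^{an}$. Since $M\to Y$ is proper, the right arrow induces a local equivalence by Lemma~\ref{top}(1). Therefore the bottom arrow does as well.
\end{proof}

Theorem~\ref{Int1} follows, because in the quasi-projective case all the spaces involved have CW homotopy type by \cite{HL}.

\begin{proof}[Proof of Corollary~\ref{Int2}]
Choose a finite normal extension $L/k$ over which $G^\circ$ is split and $\Gamma=G/G^\circ$ is constant. The space $(X_L\git G_L^\circ)^{an}$ is contractible by Theorem~\ref{Int1}. Since $Y_L=(X_L\git G_L^\circ)/\Gamma$, both parts of Lemma~\ref{finite} give the result.
\end{proof}

\begin{Rem}\label{smooth}
Let $Y$ be a good quotient of a smooth scheme $X$ by any reductive group $G\subset\GL_n$. Then $Y$ is also the good quotient of the smooth scheme $\GL_n\times^GX$ by $\GL_n$. So for statements about such $Y$ we may assume that $G=\GL_n$.
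\end{Rem}

\subsection{Cdh-cohomology}
From now on, $k$ is perfect and trivially valued. For a smooth connected $X$, Thuillier \cite[Theorem 3.26]{THU} constructed a contraction $H_t$, $0\leq t\leq1$, of $X^\beth$. In \'etale coordinates and for $t<1$, it is the lift of Construction~\ref{inflate} that preserves centers. For $t>0$, the point $H_t(x)$ lies over the generic point of $X$.

The next proposition is a variant of the comparison theorem of Molokov and Vologodsky \cite[Section 4]{MV}. We follow their method of checking descent on distinguished squares. We then compute stalks at valuation rings, which removes the need for resolution of singularities.

\begin{Prop}\label{cdh}
For every $Y$, there is a natural isomorphism $H^*_{cdh}(Y,\Z)\simeq H^*(Y^\beth,\Z)$, where the right-hand side is sheaf cohomology.
\end{Prop}
\begin{proof}
Put $\mathcal F(Y)=R\Gamma(Y^\beth,\Z)$. Lemma~\ref{top}(3) gives the Mayer--Vietoris property for abstract blow-ups. Let $U\subset Y$ and $V\to Y$ form an elementary Nisnevich square. The map $V^\beth\to Y^\beth$ is proper, the subset $U^\beth$ is closed, and its preimage is $(U\times_YV)^\beth$. By Hensel's lemma, a point of $Y(\Omega^\circ)$ centered outside $U$ lifts uniquely to $V$. So Lemma~\ref{top}(3) applies again. By Voevodsky's criterion \cite[Section 3]{CHSW}, the complex $\mathcal F(Y)$ computes the cdh-hypercohomology of $\mathcal F$.

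It remains to show that $\Z\to\mathcal F$ is a cdh-local quasi-isomorphism. By \cite{GK}, this can be tested on henselian valuation rings $R$ over $k$. By continuity of the cohomology of compact spaces, the stalk of $\mathcal F$ at $R$ is $R\Gamma(\mathcal M(R),\Z)$. Here $\mathcal M(R)$ is the space of multiplicative seminorms on $R$ bounded by $1$.

The ring $R$ is a filtered union of valuation rings of finite rank, so by continuity we may assume that its rank is finite. A point of $\mathcal M(R)$ is then either the trivial norm modulo a prime ideal, or a power of the rank one norm attached to two adjacent prime ideals. Thus $\mathcal M(R)$ is a closed interval or a point, and the stalk is $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Int3}]
Part (1) follows from Theorem~\ref{Main} and Proposition~\ref{cdh}. In (2), we may assume that $G=\GL_n$ by Remark~\ref{smooth}. The components of $X^\beth$ are contractible, so $H^i_{cdh}(Y,\Z)\simeq H^i(X^\beth,\Z)=0$ for $i>0$. Finally, Kerz, Strunk and Tamme proved that $K_{-d}(Y)\simeq H^d_{cdh}(Y,\Z)$ for every Noetherian scheme of dimension $d$ \cite[Corollary D]{KST}.
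\end{proof}

\subsection{Dual complexes}
Here we use the local form of Theorem~\ref{Main}.

\begin{proof}[Proof of Theorem~\ref{Int4}]
For $y\in Y^\beth$, let $\nu(y)\in[0,1]$ be the maximum of $|g(y)|$ over generators $g$ of the ideal of $Z$ near the center of $y$. The function $\nu$ is continuous, and $\nu^{-1}(0)=Z^\beth$. Put
\[
T=\{\nu<1\},\qquad T^*=\{0<\nu<1\}.
\]
The morphism $f$ identifies $T^*$ with the corresponding space for $(\widetilde Y,E)$. By \cite[Sections 3 and 4]{THU}, the latter deformation retracts onto $\Delta(E)\times\mathbb R_{>0}$. All these spaces have CW homotopy type by \cite{HL}. So it suffices to show that $Z^\beth\subset T$ and $T^*\subset T$ are equivalences.

Raising seminorms to a power $s\geq1$ replaces $\nu$ by $\nu^s$. Hence the inclusions $\{\nu\leq a\}\subset\{\nu\leq b\}$ are homotopy equivalences for $0<a<b<1$. The spaces $\Gamma(\{\nu\leq a\},K)$ have limit $\Gamma(T,K)$ as $a\to1$. By proper base change for $\nu$, they have colimit $\Gamma(Z^\beth,K)$ as $a\to0$. This proves that the first inclusion is an equivalence.

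For the second, write $Y$ as a good quotient $\pi\colon X\to Y$ of a smooth scheme by $\GL_n$. The sets $T$ and $T^*$ are open in $Y^\beth$. By Theorem~\ref{Main}, we may replace them by their preimages $T_X$ and $T_X^*$ in $X^\beth$. The set $T_X$ consists of the points centered on $\pi^{-1}(Z)$, and $T_X^*$ is the complement of $\pi^{-1}(Z)^\beth$ in it. Each component of $X$ surjects onto a component of $Y$, so $\pi^{-1}(Z)$ is nowhere dense. Therefore $H_t(T_X)\subset T_X^*$ for $0<t<1$, and $H_{1/2}$ is a homotopy inverse of the inclusion $T_X^*\subset T_X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alper} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. \textbf{1} (2014), 489--531.

\bibitem{BerI} V. Berkovich, \emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

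\bibitem{BGLM} L. Braun, D. Greb, K. Langlois, and J. Moraga, \emph{Reductive quotients of klt singularities}, Invent. Math. \textbf{237} (2024), 1643--1682.

\bibitem{Bredon} G. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{Burke} A. Burke, \emph{The dual complex and RC-invariant functors}, arXiv:2610.30608.

\bibitem{BPS} A. Burke, M. Popa, and W. Shen, \emph{Negative $K$-theory, motivic cohomology, and Hodge theory}, arXiv:2607.12672.

\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, and C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. \textbf{167} (2008), 549--573.

\bibitem{dFKX} T. de Fernex, J. Koll\'ar, and C. Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017), 103--129.

\bibitem{EHKV} D. Edidin, B. Hassett, A. Kresch, and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

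\bibitem{GK} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra \textbf{219} (2015), 4667--4680.

\bibitem{Hesselink} W. Hesselink, \emph{Desingularizations of varieties of nullforms}, Invent. Math. \textbf{55} (1979), 141--163.

\bibitem{HL} E. Hrushovski and F. Loeser, \emph{Non-Archimedean Tame Topology and Stably Dominated Types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem{Kemper} G. Kemper, \emph{A characterization of linearly reductive groups by their invariants}, Transform. Groups \textbf{5} (2000), 85--92.

\bibitem{Kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and resolution of quotient singularities}, New York J. Math. \textbf{19} (2013), 597--645.

\bibitem{KST} M. Kerz, F. Strunk, and G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. \textbf{211} (2018), 523--577.

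\bibitem{Kirwan} F. Kirwan, \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}, Math. Notes 31, Princeton Univ. Press, 1984.

\bibitem{KPR} H. Kraft, T. Petrie, and J. Randall, \emph{Quotient varieties}, Adv. Math. \textbf{74} (1989), 145--162.

\bibitem{HTT} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{MV} S. Molokov and V. Vologodsky, \emph{On the weight zero motivic cohomology}, arXiv preprint, 2024.

\bibitem{MFK} D. Mumford, J. Fogarty, and F. Kirwan, \emph{Geometric Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem{Neeman} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. \textbf{122} (1985), 419--459.

\bibitem{Oliver} R. Oliver, \emph{A proof of the Conner conjecture}, Ann. of Math. \textbf{103} (1976), 637--644.

\bibitem{Richardson} R. Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. \textbf{9} (1977), 38--41.

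\bibitem{Thaddeus} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. \textbf{9} (1996), 691--723.

\bibitem{THU} A. Thuillier, \emph{G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne. Application au type d'homotopie de certains sch\'emas formels}, Manuscripta Math. \textbf{123} (2007), 381--451.

\end{thebibliography}
\end{document}
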